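\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\BPbar}{\overline{BP}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}

\title{On the Kervaire Invariant Problem for Highly Connected Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that, for every $\varepsilon>0$, every $n^\varepsilon$-connected closed smooth manifold of sufficiently large dimension $n\equiv 2 \bmod 4$ has Kervaire invariant zero. In large dimensions, this extends the Hill--Hopkins--Ravenel theorem from framed manifolds to manifolds that are framed only over their $n^\varepsilon$-skeleton.

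The proof shows that, for large $j$, the element $h_j^2$ does not survive in the Adams spectral sequence of a sufficiently deep generalized Moore spectrum of any given type.
\end{abstract}
\maketitle

\section{Introduction}

The Kervaire invariant of a framed manifold of dimension $n=2q$, with $q$ odd, is the Arf invariant of a quadratic form on its middle cohomology with $\F$ coefficients. By work of Browder \cite{Browder}, Mahowald--Tangora \cite{MT}, Barratt--Jones--Mahowald \cite{BJM}, Hill--Hopkins--Ravenel \cite{HHR} and Lin--Wang--Xu \cite{LWX}, it takes the value one exactly in dimensions $2,6,14,30,62$ and $126$.

The definition needs much less than a framing. Browder \cite{Browder} and Brown \cite{Brown} defined the invariant for any manifold with a \emph{Wu orientation}, that is, a trivialization of the Wu class $v_{q+1}$ of its normal bundle. Call a manifold \emph{$k$-parallelizable} if its stable normal bundle is given a lift to the $(k-1)$-connected cover $BO\la k\ra$. Every $k$-connected manifold has such a lift. Once $k$ exceeds a constant multiple of $\log n$, the lift determines a Wu orientation (Section~\ref{sec:main}). So the Kervaire invariant problem makes sense for all highly connected manifolds.

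In this paper we prove the following.

\begin{theorem}\label{thm:main}
Let $\varepsilon>0$. For all sufficiently large $n\equiv 2\bmod 4$, every closed smooth $n$-manifold that is $k$-parallelizable for some $k\ge n^\varepsilon$ has Kervaire invariant zero. In particular, this holds for every $n^\varepsilon$-connected closed smooth $n$-manifold.
\end{theorem}

\begin{corollary}\label{cor:surgery}
Let $\varepsilon>0$, and let $n=2q\equiv 2\bmod 4$ be sufficiently large.
\begin{enumerate}
\item The Kervaire sphere of dimension $n-1$ bounds no $n^\varepsilon$-connected smooth manifold $N$ with $H_q(N;\F)=0$.
\item If $M$ is an $n^\varepsilon$-connected closed smooth $n$-manifold with $H_q(M;\F)=0$, then every smooth degree one normal map to $M$ is normally bordant to a homotopy equivalence.
\end{enumerate}
\end{corollary}

Some hypothesis on the normal bundle is necessary. Cohen--Jones--Mahowald \cite{CJM} showed that oriented manifolds immersed in codimension two have nonzero Kervaire invariant in every dimension $2^{j+1}-2$.

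The Kervaire invariant vanishes on bordism classes of Adams filtration at least $3$ (Proposition~\ref{prop:browder}). Theorem~\ref{thm:main} therefore reduces to a statement about the Thom spectra $MO\la k\ra$.

\begin{theorem}\label{thm:filtration}
Let $\varepsilon>0$. For all sufficiently large $n\equiv 2\bmod 4$, all $k\geq 1$ and all $k'\ge k+n^\varepsilon$, the image of
$$\pi_nMO\la k'\ra\longrightarrow \pi_nMO\la k\ra$$
has mod $2$ Adams filtration at least $3$.
\end{theorem}

The main input is that the obstruction to the survival of $h_j^2$ persists above every chromatic height. Generalized Moore spectra and the word ``deep'' are recalled in Fact~\ref{fact:moore}.

\begin{theorem}\label{thm:moore}
For every $L\ge1$ there is a $j_0$ with the following property. If $V$ is a sufficiently deep generalized Moore spectrum of type $L$ and $j\ge j_0$, then $h_j^2$ on the bottom cell of $V$ is not a permanent cycle in the Adams spectral sequence.
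\end{theorem}

These results are asymptotic, and our proof gives no bound on ``sufficiently large''. They do not answer the questions of Lin--Wang--Xu about $2\theta_6$ and $\theta_5^2$ \cite[Questions 1.6, 1.7]{LWX}. The following also remains open.

\begin{question}
Does Theorem~\ref{thm:main} hold with $n^\varepsilon$ replaced by a constant multiple of $\log n$?
\end{question}

The closest earlier work, and the methods we borrow, are as follows.
\begin{enumerate}
\item The unit map $S\to MO\la k\ra$.

\noindent Stolz \cite{Stolz} and Burklund--Hahn--Senger \cite{BHS1,BHS2} studied this map by Adams filtration estimates. They work in the metastable range, where the connectivity is more than a third of the dimension.

\item Norms of Real bordism.

\noindent Hill--Hopkins--Ravenel \cite{HHR} used the group $C_8$ at height $4$. Beaudry--Hill--Shi--Zeng \cite{BHSZ} constructed the corresponding theories for all cyclic $2$-groups. We need arbitrarily large groups. Our detection argument follows \cite{HHR}, but it cannot use the known Adams--Novikov $2$-line of the sphere.

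\item The augmentation ideal filtration.

\noindent Kuhn \cite{Kuhn} showed that Adams filtration of a spectrum produces exponential connectivity on its infinite loop space. Lemma~\ref{lem:doubling} is a form of his theorem.

\item Cartan--Eilenberg recursion.

\noindent Lin \cite{Lin} used a recursion on symmetric powers to bound the length of the differential on $h_j^2$ from below. We use the same recursion in Section~\ref{sec:2line}, for symmetric powers whose degree is proportional to the stem.
\end{enumerate}

The proof has three steps.
\begin{itemize}
\item Splitting off the bottom cell. With coefficients in a Moore spectrum of type $L$ and in bounded Adams--Novikov filtration, classes in $\pi_nMO\la k\ra$ come from the sphere once $k$ is a little larger than $n^{1/(L-1)}$. The exponent measures how fast isogenies can lower the valuation of $v_1$.

\item The $2$-line. In stem $2^{j+1}-2$, every class on the Adams--Novikov $2$-line of a Moore spectrum is a multiple of the Kervaire class, up to terms in a very high power of the ideal $(2,v_1,v_2,\dots)$.

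\item The gap. At a height much larger than $L$ those terms disappear, and the Gap Theorem rules out the Kervaire class.
\end{itemize}

\noindent\textbf{Organization.} Section~\ref{sec:prelim} contains preliminaries. Sections~\ref{sec:covers} and \ref{sec:power} carry out the first step, Section~\ref{sec:2line} the second, and Section~\ref{sec:gap} the third. In Section~\ref{sec:main} we prove the main theorem.

\section{Adams Towers, Moore Spectra and Wu Orientations}\label{sec:prelim}

\begin{notation}
All spectra are $2$-local, and $H=H\F$. A map is \emph{unital} if it commutes with given maps from $S$. For a map $S\to F$ with fiber $\bar F$, let $S/\bar F^r$ be the cofiber of $\bar F^{\wedge r}\to S$. If $F$ is an $E_\infty$-ring, then $S/\bar F^r$ is the ring $\mathrm{Tot}^{r-1}F^{\wedge\bullet+1}$. A class in $\pi_*X$ has Adams filtration at least $r$ exactly when it vanishes in $X\wedge S/\bar H^r$.

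We use Hazewinkel's generators of $BP_*$, and put $I_L=(2,v_1,\dots,v_{L-1})$ and $I=\bigcup_L I_L$.
\end{notation}

\begin{fact}[{\cite[Section 4 and Proposition 7.10]{HS}}]\label{fact:moore}
For each $L\ge 1$ there is a tower of finite spectra $V$ of type $L$ and unital maps, with the following properties.
\begin{enumerate}
\item $BP_*V=BP_*/J$, where $J=(2^{a_0},v_1^{a_1},\dots,v_{L-1}^{a_{L-1}})$. All exponents tend to infinity along the tower.
\item Each $V$ has a left unital multiplication.
\item If $X$ is a finite spectrum of type at least $L$, or a finite extension of $H$-modules, then every map $S\to X$ extends over some $V$.
\end{enumerate}
\end{fact}

A \emph{generalized Moore spectrum} means a term of this tower, and \emph{deeper} means further along it.

Let $BO\la v_{q+1}\ra$ be the fiber of $v_{q+1}\colon BO\to K(\F,q+1)$, and let $MW$ be its Thom spectrum. Brown's Kervaire invariant is a homomorphism $\pi_{2q}MW\to\Z/8$. On framed manifolds it is four times the classical invariant \cite{Brown}. It depends on an auxiliary choice, which will not matter here. The next result is essentially Browder's \cite{Browder}; see also \cite{CJM}.

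\begin{proposition}\label{prop:browder}
Every class in $\pi_{2q}MW$ of Adams filtration at least $3$ is zero.
\end{proposition}

\begin{proof}
Through degree $2q$, the stable homotopy of $K(\F,q)$ is $\Z/2$ in degrees $q$ and $2q$ and zero otherwise. Take the fiberwise suspension spectrum of $BO\la v_{q+1}\ra\to BO$, and form the fiberwise Postnikov tower of its reduced part. This shows that, through degree $2q$, the spectrum $MW$ agrees with an extension of $MO$, $\Sigma^qH\wedge MO$ and $\Sigma^{2q}H\wedge MO$. These are three $H$-modules. A map to such an extension is null if it factors through a composite of three maps that are zero on homology.
\end{proof}

\section{Connective Covers of $BO$}\label{sec:covers}

For a connected spectrum $g$ and an $E_\infty$-ring $R$, write $R[\Omega^\infty g]=R\wedge\Sigma^\infty_+\Omega^\infty g$. This is an augmented $E_\infty$-$R$-algebra.

\begin{lemma}[compare {\cite[Theorem 1.1]{Kuhn}}]\label{lem:doubling}
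Let $R$ be a connective $E_\infty$-ring. Let $g_s\to\dots\to g_0$ be maps of connected spectra, each of which becomes null as a map of $R$-modules after smashing with $R$. Then $R[\Omega^\infty g_s]\to R[\Omega^\infty g_0]$ factors through an augmented $E_\infty$-$R$-algebra whose augmentation ideal is $2^s$-connective.
\end{lemma}

\begin{proof}
For a nonunital $E_\infty$-$R$-algebra $\mathcal I$, let $\mathcal I^2$ be the fiber of the natural algebra map $\mathcal I\to TAQ(\mathcal I)$, where the target has the trivial multiplication. If $\mathcal I$ is $c$-connective with $c\geq1$, then $\mathcal I^2$ is $2c$-connective \cite[Proposition 2.22]{KP}.

Let $\mathcal I_i$ be the augmentation ideal of $R[\Omega^\infty g_i]$. Then $TAQ(\mathcal I_i)\simeq R\wedge g_i$ naturally \cite{BM}. The functor $TAQ$ is left adjoint to the trivial algebra functor, so $\mathcal I_{i+1}\to \mathcal I_i$ lifts to $\mathcal I_i^2$. By naturality, $\mathcal I_s\to \mathcal I_0$ lifts to the $s$-fold iterate $(\cdots(\mathcal I_0^2)^2\cdots)^2$.
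\end{proof}

Let $\beta\in\pi_8ko$ be the Bott class, and put $Y_\ell=MO\la 8\ell\ra/S$ for $\ell\ge1$.

\begin{proposition}\label{prop:covers}
Let $R$ be a connective $E_\infty$-ring with $\beta^m=0$ in $\pi_*(R\wedge ko)$.
\begin{enumerate}
\item The map $R\wedge Y_{\ell+ms}\to R\wedge Y_\ell$ factors through a $2^s$-connected spectrum.
\item The map $BO\la 8(\ell+ms)\ra\to BO\la 8\ell\ra$ is zero on reduced $R$-homology in degrees less than $2^s$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $BO\la 8\ell\ra=\Omega^\infty\Sigma^{8\ell}ko$, and the covering maps are multiplication by powers of $\beta$. So (2) follows from Lemma~\ref{lem:doubling}.

For (1), put $A_\ell=R[\Omega^\infty\Sigma^{8\ell-1}ko]$. Then $R\wedge MO\la 8\ell\ra=R\wedge_{A_\ell}R$, formed using the $J$-homomorphism on one side and the augmentation on the other \cite{ABGHR}. By Lemma~\ref{lem:doubling}, $A_{\ell+ms}\to A_\ell$ factors through an augmented algebra $A$ with $2^s$-connective augmentation ideal $\mathcal I$. The map in (1) then factors through the cofiber of $R\to R\wedge_AR$, which is $\Sigma R\wedge_A\mathcal I$.
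\end{proof}

\section{Power Operations and Isogenies}\label{sec:power}

In this section, fix $L\geq2$ and a generalized Moore spectrum $V$ of type $L$. Put $Q=BP\wedge V$, so that $\pi_*Q=BP_*/J$. We would like to apply Proposition~\ref{prop:covers} to $Q$, but $Q$ is not an $E_\infty$-ring. The following is a substitute in a range of degrees.

\begin{theorem}\label{thm:ring}
There is a constant $C$ such that, for every $n\ge2$, there are a connective $E_\infty$-ring $R$, a unital map $R\to\tau_{\le n}Q$, and an integer $m\le Cn^{1/(L-1)}\log n$ with $\beta^m=0$ in $\pi_*(R\wedge ko)$.
\end{theorem}

\begin{notation}
Let $N>L$, and let $E$ be a Lubin--Tate spectrum of height $N$ over $\F$. Thus $E_0=\Z_2[[u_1,\dots,u_{N-1}]]$ carries the $2$-typical formal group law with $v_i=u_i$ for $i<N$, $v_N=1$, and $v_i=0$ for $i>N$.

A \emph{point} is a local homomorphism $y$ from $E_0$ to the ring of integers of a finite extension of $\mathbb Q_2$. It has a formal group law $F_y$. We normalize $\val(2)=1$.

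Let $\mathcal X_0$ be the set of points with $\val y(u_i)\ge1$ for $1\le i<L$. Let $\mathcal X_a$ be the set of points $y$ admitting an isogeny $F_{y_0}\to F_y$ of degree at most $2^a$, for some $y_0\in\mathcal X_0$.
\end{notation}

The next estimate is in the spirit of the theory of canonical subgroups.

\begin{lemma}\label{lem:val}
If $y\in\mathcal X_a$, then $\val y(u_1)\ge 2^{-5-a/(L-1)}$.
\end{lemma}

\begin{proof}
Let $\varphi\colon F_{y_0}\to F_y$ have degree $2^b$, with $b\le a$. Write the two logarithms as $\log_0=\sum \ell_ix^{2^i}$ and $\log_y=\sum\ell_i'x^{2^i}$. Hazewinkel's recursion
$$2\ell_i=\sum_{k<i}\ell_kv_{i-k}^{2^k}$$
and induction give $\val\ell_i\ge -i/L$.

Put $\delta=\val y(u_1)$, and suppose that $\delta<2^{-\nu}$ for an integer $\nu\geq1$. For $i\le\nu$, the term $k=i-1$ has strictly the smallest valuation in the recursion for $\ell_i'$. Hence $\val\ell_i'=-i+(2^i-1)\delta$.

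For a power series $f=\sum f_ix^i$ converging on the open unit disc and a rational $t>0$, put $w_t(f)=\min_i(\val f_i+it)$. This is the minimum of $\val f$ on the disc $\val x\ge t$. The series $\varphi$ maps this disc onto the disc $\val x\ge w_t(\varphi)$, and $w_t(\varphi)\le 2^bt$. Take $t=2^{-\nu-b}$. Then
$$w_t(\log_y\circ\varphi)\le w_{2^{-\nu}}(\log_y)\le\val\ell'_\nu+1<2-\nu.$$
On the other hand, $\log_y\circ\varphi=\varphi'(0)\log_0$, so
$$w_t(\log_y\circ\varphi)\ge\min_i\,(2^it-i/L)\ge-(\nu+a)/L.$$
Thus $\nu<(a+2L)/(L-1)\le 4+a/(L-1)$, and the lemma follows.
\end{proof}

Choose $c\geq 1$ with $I_L^c\subset J$, and define a decreasing sequence of ideals
$$\fb_a=\{x\in E_0:\ \val y(x)\ge a+c\ \text{ for all } y\in\mathcal X_a\}.$$
The ring $E^0BC_2=E_0[[z]]/[2](z)$ is free over $E_0$ on the $z^i$ with $i<2^N$. Write the total power operation as $P(x)=\sum_{i<2^N}P_i(x)z^i$.

\begin{lemma}\label{lem:ideals}
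\begin{enumerate}
\item $\fb_0\subset JE_*$.
\item If $x\in\fb_{a+1}$, then $P_i(x)\in\fb_a$ for all $i$.
\item If $m\ge 32(a+c)2^{a/(L-1)}$, then $2^m$ and $u_1^m$ lie in $\fb_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $x=\sum x_\alpha u^\alpha\in\fb_0$, and substitute $u_i=2w_i$ for $i<L$. The resulting series has valuation at least $c$ at every point with $\val w_i\geq 0$ and $\val u_k>0$ for $k\geq L$. So all its coefficients have valuation at least $c$. That is, $\val x_\alpha+\alpha_1+\dots+\alpha_{L-1}\ge c$, and so $x\in I_L^cE_*$.

For (2), fix $y\in\mathcal X_a$, and put $p(z)=\sum y(P_i(x))z^i$. Then $p(0)=y(x)^2$. If $\zeta$ is a nonzero $2$-torsion point of $F_y$, then $p(\zeta)=y'(x)$, where $y'$ classifies the quotient $F_y/\la\zeta\ra$ \cite{Ando,Strickland}. Since $y'\in\mathcal X_{a+1}$, we have $\val p(\zeta)\ge a+c+1$ at all $2^N$ roots of $[2](z)$. The derivative of $[2](z)$ at each root is $2$ times a unit. By Lagrange interpolation, the coefficients of $p$ have valuation at least $a+c$.

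Part (3) follows from Lemma~\ref{lem:val}.
\end{proof}

A \emph{Koszul module} on an ideal $\fb$ is a finite smash product over $E$ of modules $E/x$ with $x\in\fb$. Repetitions are allowed. We write $D_M$ for the $M$th extended power of spectra, and $D_M^E$ for that of $E$-modules.

\begin{lemma}\label{lem:koszul}
For every Koszul module $K$ on $\fb_{a+1}$, there are a Koszul module $K'$ on $\fb_a$ and a unital $E$-module map $D_2^EK\to K'$.
\end{lemma}

\begin{proof}
There are natural maps $D^E_2(K_1\wedge_EK_2)\to D_2^EK_1\wedge_ED_2^EK_2$. So we may assume that $K=E/x$. Let $K'$ be the Koszul module on $x$ and all the $P_i(x)$. These lie in $\fb_a$ by Lemma~\ref{lem:ideals}(2).

The two-cell filtration of $E/x$ exhibits $D_2^EK$ as the cofiber of a map $U\to D_2^EE$. Here $U$ is a pushout
$$E\wedge BC_{2+}\longleftarrow E\longrightarrow E,$$
whose left map is the inclusion of the base point. The composite of $U\to D_2^EE$ with the multiplication $D_2^EE\to E$ restricts to $P(x)$ and to $x$ on the two ends. Both become null in $K'$. Since the left map is split injective, a map out of $U$ is determined up to homotopy by these two restrictions. Hence $D_2^EE\to E\to K'$ extends over $D_2^EK$.
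\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ring}]
Let $M=2^a$ be the least power of $2$ with $M\ge2n+2$. Let $m$ be the least integer allowed by Lemma~\ref{lem:ideals}(3). It has the required size and does not depend on $N$. Let $v\in\pi_2MU$ be the coefficient of $xy$ in the universal formal group law, and put $A=MU/(2^m,v^m)$, with unit $e\in\pi_0A$.

Regard $A$ as a spectrum and form the graded $E_\infty$-ring $\bigvee_iD_iA$. Let $R$ be the weight zero part of its localization at $e$:
$$R=\operatorname{colim}\,(D_1A\xrightarrow{\ e\ }D_2A\xrightarrow{\ e\ }\cdots).$$
This is a connective $E_\infty$-ring with a unital map $A\to R$.

We first check that $\beta^m=0$ in $\pi_*(R\wedge ko)$. In $\pi_2(MU\wedge ku)$, the complex Bott class is congruent to $v$ modulo $2$. So the image of $\beta^m$ lies in $(2,v)^{4m}\pi_*(MU\wedge ku)$. Since $\eta=0$ in $MU$, the map $MU\wedge ko\to MU\wedge ku$ is a split injection of $MU$-modules. Hence $\beta^m\in(2^m,v^m)\pi_*(MU\wedge ko)$. It therefore vanishes in $A\wedge ko$, and so in $R\wedge ko$.

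The homology of $\bigvee_iD_iA$ is polynomial on $e$ and on further Dyer--Lashof generators, each of degree at least half its weight \cite{CLM}. So $R/D_MA$ is $(n+1)$-connected. Let $Y$ be a finite $(n+1)$-skeleton of $D_MA$. Then $\tau_{\le n}Y\simeq\tau_{\le n}R$, and it remains to construct a unital map $Y\to Q$.

The orientation of $E$ sends $v$ to a unit multiple of $u_1$. This gives a unital map from $A$ to $K=E/(2^m,u_1^m)$, which is a Koszul module on $\fb_a$. Applying Lemma~\ref{lem:koszul} $a$ times, we obtain maps
$$Y\to D_MA\to (D_2)^{\circ a}A\to (D_2^E)^{\circ a}K\to K_0\to E\wedge V,$$
where $K_0$ is a Koszul module on $\fb_0$. The second map is the transfer to a Sylow $2$-subgroup, which has odd degree on the bottom cell. The last map exists by Lemma~\ref{lem:ideals}(1) and the multiplication on $V$. After rescaling, the composite is unital.

Let $Y^\vee$ be the dual of $Y$, and let $\mathcal C$ be the cokernel of $BP_*(V\wedge Y^\vee)\to BP_*V$. By Landweber exactness, we have shown that $E_*\otimes_{BP_*}\mathcal C=0$ for every $N>L$. The comodule $\mathcal C$ is finitely presented and does not depend on $N$. If it were nonzero, it would map onto a suspension of some $BP_*/I_k$ \cite{Landweber}, and then $E_*\otimes_{BP_*}\mathcal C\ne0$ for $N\ge k$. So $\mathcal C=0$, and the unit of $Q$ extends over $Y$.
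\end{proof}

\begin{theorem}\label{thm:split}
Let $r\geq1$ and $Z=V\wedge S/\BPbar^{\,r}$. There is a constant $C$ with the following property. If $n\ge2$ and $k'-k\ge Cn^{1/(L-1)}(\log n)^2$, then the image of
$$\pi_nMO\la k'\ra\longrightarrow\pi_n(Z\wedge MO\la k\ra)$$
is contained in the image of $\pi_nZ$.
\end{theorem}

\begin{proof}
We may assume that $k=8\ell$. Take $R$ and $m$ from Theorem~\ref{thm:ring}, and put $s=\lceil\log_2n\rceil$. Let $X$ be connective, and let $\ell'\geq 1$. By Proposition~\ref{prop:covers}(1), the map
$$\pi_n(X\wedge Y_{\ell'+ms})\longrightarrow\pi_n(R\wedge X\wedge Y_{\ell'})$$
is zero. Its target maps to $\pi_n(\tau_{\le n}Q\wedge X\wedge Y_{\ell'})=\pi_n(Q\wedge X\wedge Y_{\ell'})$. So every class in $\pi_n(X\wedge Y_{\ell'+ms})$ has its image in $\pi_n(X\wedge Y_{\ell'})$ lifting to $\pi_n(\bar Q\wedge X\wedge Y_{\ell'})$. Since $\bar Q$ is connective, we can repeat this. Thus the image of $\pi_nY_{\ell+rms}\to\pi_nY_\ell$ lifts to $\pi_n(\bar Q^{\wedge r}\wedge Y_\ell)$.

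The map $\bar Q\wedge Q\to Q$ is null, because $Q$ has a left unital multiplication. The spectrum $Z$ is an extension of the $r$ spectra $Q\wedge\BPbar^{\wedge i}$, $i<r$. Hence $\bar Q^{\wedge r}\to S\to Z$ is null. So $\pi_nY_{\ell+rms}\to\pi_n(Z\wedge Y_\ell)$ is zero, which proves the theorem.
\end{proof}

\section{The Adams--Novikov $2$-Line of a Moore Spectrum}\label{sec:2line}

Fix $L\ge1$. In this section, \emph{weight} means half the internal degree.

\begin{notation}
Let $\cP=BP_*BP/I=\F[t_1,t_2,\dots]$. For $b\ge0$, let $\cP_b\subset\cP$ be the Hopf algebra of $2^b$th powers. The quotient $\Lambda_b=\cP_b/\!/\cP_{b+1}$ is exterior on primitive generators. Let $W_b$ be the $\cP_b$-comodule with basis $x_k$ of weight $2^k$, for $k\ge b$, and coaction
$$x_k\longmapsto\sum_{i=b}^k x_i\otimes t_{k-i}^{2^i}.$$
Both $W_b/x_b$ and the space of squares in $\Sym^2W_b$ are isomorphic to $W_{b+1}$.

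Put $b'=\max(b,L)$. A $\cP_b$-comodule has \emph{shape} $(e,d)$ if, up to a shift of weights, it is $\Sym^eW_{b'}\otimes T$, where $T$ is a tensor product of symmetric powers of $W_b$ of total degree $d$. Its \emph{size} is $2^{b'}e$.
\end{notation}

\begin{lemma}[compare {\cite[Lemmas 3.3, 3.5]{Lin}}]\label{lem:step}
Let $X$ have shape $(e,d)$, size $\sigma$ and lowest weight $\mu$. Suppose that $H^s(\cP_b;X)\neq0$ in weight $w$. Then, for some $0\le i\le s$, there is a $\cP_{b+1}$-comodule $X_1$ of shape $(e_1,d_1)$, size $\sigma_1$ and lowest weight $\mu_1$, such that $H^{s-i}(\cP_{b+1};X_1)\ne0$ in weight $w$, $d_1\le d+i$, and
\begin{align*}
&\sigma_1\le\sigma, && 0\le\mu_1-\mu\le 2^bd &&\text{if } i=0,\\
&\sigma_1\le2\sigma, && 0\le\mu_1-\mu\le\sigma+2^b(d+i) &&\text{if } i>0.
\end{align*}
\end{lemma}

\begin{proof}
Filter each factor of $T$ by powers of $x_b$. The quotients of $T$ are shifts of tensor products of symmetric powers of $W_{b+1}$, of total degree at most $d$. Their lowest weights exceed that of $T$ by between $0$ and $2^bd$. They are trivial over $\Lambda_b$. By the Cartan--Eilenberg spectral sequence \cite[A1.3.14]{Ravenel}, it remains to describe $H^*(\Lambda_b;\Sym^eW_{b'})$ as a $\cP_{b+1}$-comodule.

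The connecting map of $0\to\F x_b\to W_b\to W_{b+1}\to0$ identifies $H^1(\Lambda_b)$ with $W_{b+1}$, with weights lowered by $2^b$. So $H^i(\Lambda_b)$ is a shift of $\Sym^iW_{b+1}$ with lowest weight $2^bi$. If $b<L$, then $W_L$ is trivial over $\Lambda_b$, and we are done.

Let $b\ge L$. Then $H^*(\Lambda_b;\Sym W_b)$ is the cohomology of $\Sym W_b\otimes\F[y_k:k>b]$ with differential $x_b\partial$, where $\partial=\sum_{k>b} y_k\,\partial/\partial x_k$. The operator $\partial$ is exact in positive cohomological degrees. Its kernel in degree zero is $\F[x_b,x_k^2:k>b]$.

It follows that $H^0(\Lambda_b;\Sym^eW_b)$ is a shift of $\Sym^{\lfloor e/2\rfloor}W_{b+1}$ with the same lowest weight as $\Sym^eW_b$. This gives the case $i=0$. It also follows that $x_b$ annihilates the higher cohomology. So for $i\geq1$ there are short exact sequences of $\cP_{b+1}$-comodules
$$0\to H^i(\Lambda_b;\Sym^eW_b)\to\Sym^eW_{b+1}\otimes H^i(\Lambda_b)\to x_b\otimes H^{i+1}(\Lambda_b;\Sym^{e-1}W_b)\to0.$$
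Splicing them resolves the higher cohomology by the comodules
$$x_b^l\otimes\Sym^{e-l}W_{b+1}\otimes H^{i}(\Lambda_b),\qquad 0\le l\le e,$$
each placed in total cohomological degree $i\ge 1$. The lowest weight of such a comodule exceeds that of $\Sym^eW_b$ by $2^b(e-l+i)$. This gives the case $i>0$.
\end{proof}

\begin{lemma}\label{lem:weights}
There is a constant $C$, depending only on $L$, with the following property. If $e\ge1$ and $H^2(\cP;\Sym^eW_L)\ne0$ in weight $w$, then $w=w_0+w_1$, where $2^Le\le w_0\le Ce$ and $w_1$ is a sum of at most two powers of $2$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:step} for $b=0,1,\dots,B-1$, where $B$ is least with $2^B>2^{L+2}e$. The integers $i$ add up to some $p\le2$, so the size never exceeds $2^{L+2}e$. The final comodule therefore has shape $(0,d)$ with $d\le p$. Its lowest weight $\mu$ lies between $2^Le$ and a constant multiple of $e$. Its cohomology $H^{2-p}(\cP_B;-)$ is nonzero in weight $w$.

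If $d=0$, we are done, because $H^1(\cP_B)$ and $H^2(\cP_B)$ are spanned by products of the classes $[t_1^{2^a}]$ \cite{Adams}.

Suppose that $p=2$. The primitives of $W_B$ and $\Sym^2W_B$ are their bottom classes. A primitive of $W_B\otimes W_B$ has no term $x_k\otimes x_l$ with $k,l>B$, as one sees by applying the operator dual to $t_{k-B}^{2^B}$. Projecting to $W_{B+1}$ in either factor then shows that it involves only $x_B$ and $x_{B+1}$. Hence $\mu\le w\le\mu+2^{B+1}$.

Finally, suppose that $p=d=1$. Regard $W_B$ as having shape $(1,0)$, and apply Lemma~\ref{lem:step} once more. This reduces to one of the two previous cases.
\end{proof}

Let $\vartheta_j\in\Ext^{2,2^{j+1}}_{BP_*BP}(BP_*,BP_*)$ be the class of $\frac12d(t_1^{2^j})$ in the cobar complex. Modulo $I$, this cocycle is $t_1^{2^{j-1}}|t_1^{2^{j-1}}$.

\begin{proposition}\label{prop:2line}
There is a constant $\kappa>0$, depending only on $L$, with the following property. Let $BP_*/J$ be the homology of a generalized Moore spectrum of type $L$, and let $j$ be sufficiently large. Then every class in $\Ext^{2,2^{j+1}}_{BP_*BP}(BP_*,BP_*/J)$ has the form $a\vartheta_j+x'$, where $a\in\Z$ and $x'$ is represented by a cocycle with coefficients in $I^{\lfloor\kappa2^j\rfloor}$.
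\end{proposition}

\begin{proof}
Filter the cobar complex by powers of $I$. The associated graded is the cobar complex of $\cP$ with coefficients in
$$\mathrm{gr}=\F[\bar v_0,\bar v_1,\dots]/(\bar v_0^{a_0},\dots,\bar v_{L-1}^{a_{L-1}}),$$
where the coaction on $\bar v_k$ is given by the same formula as on $x_k\in W_0$ \cite[Section 4.3]{Ravenel}. The comodule $\mathrm{gr}^i$ has a finite filtration with quotients $\bar v^\alpha\otimes\Sym^eW_L$, with weights lowered by $e$. Here $\bar v^\alpha$ runs through the finitely many nonzero monomials in $\bar v_0,\dots,\bar v_{L-1}$, and $e=i-|\alpha|$.

Let $C$ be as in Lemma~\ref{lem:weights}, put $\kappa=1/(8C)$, and let $i\le\kappa2^j$. Let $\omega$ be the weight of $\bar v^\alpha$, which is bounded independently of $j$. Suppose that the corresponding quotient has nonzero $H^2$ in weight $2^j$.

If $e\ge1$, then $2^j-\omega=(w_0-e)+w_1$, with $0<w_0-e\le2^j/8$. So $w_1<2^j$. Since $w_1$ has at most two binary digits, $w_1\le\frac34 2^j$. This is impossible for large $j$.

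If $e=0$, then $2^j-\omega$ is a sum of two powers of $2$. For large $j$ this forces $\omega=0$, so that $\bar v^\alpha=\bar v_0^i$.

Thus $H^2(\cP;\mathrm{gr}^i)$ is spanned in weight $2^j$ by the leading term of $2^i\vartheta_j$. The result follows by induction on $i$.
\end{proof}

\section{The Gap Theorem with Coefficients}\label{sec:gap}

Let $h\ge2$ be a power of $2$, and let $G$ be a cyclic group of order $2h$ with generator $\gamma$. We use the following results on the norm $MU^{((G))}$ of Real bordism and its quotient $BP^{((G))}\la1\ra$.

\begin{theorem}[Hill--Hopkins--Ravenel, Beaudry--Hill--Shi--Zeng]\label{thm:hhr}
There is a class $D$ in a degree that is a multiple of the regular representation, such that the ring $\Omega=D^{-1}MU^{((G))}$ and its module $\Omega'=D^{-1}BP^{((G))}\la1\ra$ have the following properties.
\begin{enumerate}
\item The geometric fixed points of $\Omega$ vanish for all nontrivial subgroups, and $\pi_*^G\Omega$ has a unit whose degree is a power of $2$.
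\item $\pi_{-2}^G\Omega'=0$.
\item The underlying homotopy of $\Omega'$ is the quotient ring
$$B_*=\Z_{(2)}[t,\gamma t,\dots,\gamma^{h-1}t][D^{-1}],\qquad |t|=2,\quad \gamma^ht=-t,$$
of the underlying homotopy of $\Omega$. The element $t$ is a unit. It is the coefficient $t_1$ of the strict isomorphism by which $\gamma$ acts on the $2$-typical formal group law.
\item The sequence $2,v_1,\dots,v_{h-1}$ is regular in $B_*$, and $B_*/I_h=\F[t^{\pm1}]$.
\end{enumerate}
\end{theorem}

Part (1) is \cite[Theorem 1.8]{BHSZ} and its proof, following \cite[Sections 9, 10]{HHR}. Part (2) is \cite[Theorem 8.3]{HHR}. It applies because quotients of $MU^{((G))}$ by orbits of polynomial generators are pure and isotropic, by \cite[Section 6]{HHR}. For (3) and (4), see \cite[Section 1.3 and Theorem 1.2]{BHSZ}.

For a $G$-spectrum $X$, let $F^rX$ be the spectrum of equivariant maps to $X$ from the $r$-skeleton of the bar construction $EG$.

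\begin{proposition}\label{prop:gap}
Let $U$ be a generalized Moore spectrum of type $h$. There are a deeper one $U'$ and an integer $r\ge4$ such that
$$\pi_nF^r(\Omega'\wedge U')\longrightarrow\pi_nF^3(\Omega'\wedge U)$$
is zero for $n=2^{j+1}-2$ and all sufficiently large $j$.
\end{proposition}

\begin{proof}
By the periodicity in Theorem~\ref{thm:hhr}(1), it suffices to treat $n=-2$.

The same part shows that $\Omega\wedge\widetilde EG=0$. So the Euler class of a faithful two-dimensional representation is nilpotent in $\Omega$. Hence the tower $\{F^r\Omega'\}$ is pro-constant with value $(\Omega')^G$. By Theorem~\ref{thm:hhr}(2), there is an $r\geq4$ such that $\pi_{-2}F^r\Omega'\to\pi_{-2}F^3\Omega'$ is zero.

Let $\mathfrak m=I_hB_*\cap B_0$. For $x\in\pi_0\Omega$, the coefficients of $\prod_{g\in G}(T-gx)$ are sums of transfers of norms. So they lift to $\pi_0\Omega^{hG}$. Apply this to lifts of finitely many generators of the algebra $B_0$ and of the ideal $\mathfrak m$. We obtain a finitely generated $\Z_{(2)}$-subalgebra $\Lambda\subset\pi_0\Omega^{hG}$ over which $B_0$ is finite. Moreover, the preimage $\mathfrak n\subset\Lambda$ of $\mathfrak m$ generates an $\mathfrak m$-primary ideal of $B_0$.

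Let $U'$ run through the tower of type $h$. The groups $\pi_iF^s(\Omega'\wedge U')$ are finite, and each is killed by a power of $\mathfrak n$. So there is a natural map
$$\Lambda^\wedge_{\mathfrak n}\otimes_\Lambda\pi_iF^s\Omega'\longrightarrow\lim_{U'}\pi_iF^s(\Omega'\wedge U').$$
For $s=0$, both sides are the $\mathfrak m$-adic completion of $B_i$. Completion of the noetherian ring $\Lambda$ is flat, and inverse limits of finite groups are exact. By the five lemma, the map is an isomorphism for all $s$.

It follows that $\lim_{U'}\pi_{-2}F^r(\Omega'\wedge U')$ maps to zero in $\pi_{-2}F^3(\Omega'\wedge U)$. Since the groups in this limit are finite, one of them already maps to zero.
\end{proof}

Let $\cO=\Z_2[\zeta]$, where $\zeta$ is a primitive $2h$th root of unity. Let $\gamma$ act $\cO$-linearly on $\cO[w^{\pm1}]$ by $\gamma w=\zeta w$. The assignment $\gamma^it\mapsto\zeta^iw$ lifts the quotient map $B_*\to B_*/I_h$. So it inverts $D$, and it defines an equivariant ring map $B_*\to\cO[w^{\pm1}]$ carrying $I_h$ into the ideal $(1-\zeta)$.

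Choose $U$ so deep that its ideal $J_U$ maps into $(2h)$. For $2^j\geq 2h$, the group $G$ fixes $w^{2^j}$. We obtain a homomorphism
$$\mathrm{ev}\colon\Ext^{2,2^{j+1}}_{BP_*BP}(BP_*,BP_*/J_U)\to H^2(G;B_{2^{j+1}}/J_U)\to H^2(G;\cO/2h)=\cO/2h.$$

\begin{lemma}\label{lem:ev}
Suppose that $\kappa(2^h-1)>1$, and let $j$ be sufficiently large. Then $\mathrm{ev}(\vartheta_j)=h\ne0$. Moreover, $\mathrm{ev}$ vanishes on cocycles with coefficients in $I^{\lfloor\kappa2^j\rfloor}$.
\end{lemma}

\begin{proof}
The function $g\mapsto t_1(g)/w\in\cO$ reduces to the nontrivial homomorphism $\chi\colon G\to\F$. For large $j$, its $2^j$th power is congruent modulo $4h$ to the $\{0,1\}$-valued lift of $\chi$. So $\mathrm{ev}(\vartheta_j)$ is the image of the integral Bockstein of $\chi$. This is the element $h$ of $H^2(G;\Z)=\Z/2h$.

A monomial of weight at most $2^j$ contains at most $2^j/(2^h-1)$ factors $v_i$ with $i\ge h$. If it lies in $I^{\lfloor\kappa2^j\rfloor}$, then it lies in a power of $I_h$ whose exponent tends to infinity with $j$. So its image is divisible by $2h$.
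\end{proof}

\begin{theorem}\label{thm:vanish}
For every $L\ge1$ there are a generalized Moore spectrum $V$ of type $L$, an integer $r$, and a unital map
$$\phi\colon V\wedge S/\BPbar^{\,r}\longrightarrow S/\bar H^3$$
that is zero on $\pi_n$ for all sufficiently large $n\equiv2\bmod4$.
\end{theorem}

\begin{proof}
Let $\kappa$ be as in Proposition~\ref{prop:2line}. Choose a power of two $h\ge\max(L,2)$ with $\kappa(2^h-1)>1$. Choose $U$ as above, and then $U'$ and an integer $r-1\geq4$ as in Proposition~\ref{prop:gap}. By Fact~\ref{fact:moore}(3), there is a $V_0$ of type $L$ with unital maps to $U'$ and to $S/\bar H^5$. Let $V$ be deeper than $V_0$, with a strictly larger exponent of $2$. Define $\phi$ as the composite
$$V\wedge S/\BPbar^{\,r}\to V_0\wedge S/\bar H^5\to S/\bar H^5\to S/\bar H^3,$$
where the middle map uses the multiplication of $S/\bar H^5$. Note that $\phi$ factors through $V_0\wedge S/\bar H^3$.

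Suppose that $n+2$ is not a power of $2$. The only classes of the Adams $E_2$-page of the sphere in stem $n$ and filtration at most $2$ are products $h_ah_b$ with $2\le a\le b-2$. For large $n$ they support nonzero $d_2$-differentials (see the proof of \cite[Corollary 1.5]{LWX}). So $\pi_n(S/\bar H^5)\to\pi_n(S/\bar H^3)$ is zero.

Now let $n=2^{j+1}-2$ and $\alpha\in\pi_n(V\wedge S/\BPbar^{\,r})$. Let $\alpha_0$ be its image in $V_0\wedge S/\BPbar^{\,r}$.

We claim that $\alpha_0$ has Adams--Novikov filtration at least $2$. The component of $\alpha$ in filtration $0$ is a primitive $f\in BP_nV$. Evaluating the coaction on the strict isomorphism $x\mapsto-[-1](x)$ gives $f=(-1)^{n/2}f=-f$. So $2f=0$, and $f$ maps to zero in $BP_*V_0$. Filtration $1$ vanishes by evenness. This proves the claim.

By Proposition~\ref{prop:2line}, the class of $\alpha_0$ on the $2$-line is $x=a\vartheta_j+x'$. The complex orientation and the action of $G$ on $\Omega$ give maps of towers
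$$S/\BPbar^{\,s+1}\to\mathrm{Tot}^{s}\Omega^{\wedge\bullet+1}\to F^s\Omega\to F^s\Omega'.$$
By Proposition~\ref{prop:gap}, the image of $\alpha_0$ in $\pi_nF^3(\Omega'\wedge U)$ is zero. Its leading term is the image of $x$ in $H^2(G;B_{2^{j+1}}/J_U)$. No differential hits this group, by evenness. So $\mathrm{ev}(x)=0$, and Lemma~\ref{lem:ev} shows that $a$ is even.

Therefore $x$ is represented by a cocycle with coefficients in $I$. The Thom map $BP\to H$ kills $I$, so $x$ maps to zero on the Adams $E_2$-page of $V_0$. Thus $\alpha$ vanishes in $V_0\wedge S/\bar H^3$, and $\phi(\alpha)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moore}]
Take any Moore spectrum deeper than the $V$ of Theorem~\ref{thm:vanish}. Suppose that $h_j^2$ on its bottom cell is a permanent cycle, represented by a homotopy class $\alpha$. Let $\theta\in\pi_{2^{j+1}-2}(S/\bar H^3)$ be the nonzero class given by $h_j^2$. The image of $\alpha$ in $V_0\wedge S/\bar H^3$ is $\theta$ on the bottom cell. So $\phi(\alpha)=\theta\ne0$, which is impossible for large $j$.
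\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:filtration}]
Choose $L\geq2$ with $1/(L-1)<\varepsilon$. Take $Z=V\wedge S/\BPbar^{\,r}$ and $\phi$ from Theorem~\ref{thm:vanish}. For large $n$, the hypothesis $k'-k\ge n^\varepsilon$ implies that of Theorem~\ref{thm:split}. So the image of any $x\in\pi_nMO\la k'\ra$ in $\pi_n(Z\wedge MO\la k\ra)$ comes from a class $\alpha\in\pi_nZ$.

Apply $\phi$. Since $\phi$ is unital and $\phi(\alpha)=0$, the image of $x$ in $\pi_n(S/\bar H^3\wedge MO\la k\ra)$ is zero. This says that the image of $x$ in $\pi_nMO\la k\ra$ has Adams filtration at least $3$.
\end{proof}

We now specify the Wu orientation of a highly parallelizable manifold of dimension $n=2q$. Put $k_0=8\lceil\log_2n\rceil+8$. Apply Proposition~\ref{prop:covers}(2) with $R=H$ and $m=1$. It shows that $v_{q+1}$ vanishes on $BO\la k_0\ra$, a fact that goes back to Stong \cite{Stong}. So there is a lift
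$$BO\la k_0\ra\longrightarrow BO\la v_{q+1}\ra.$$
Two lifts differ by a class in $H^q(BO\la k_0\ra;\F)$. By the same proposition, they agree on $BO\la 2k_0\ra$. Thus a $2k_0$-parallelizable $n$-manifold has a canonical Wu orientation. For a framed manifold it is the usual one.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For large $n$, we have $n^\varepsilon\geq 2k_0+n^{\varepsilon/2}$. By Theorem~\ref{thm:filtration}, the class of the manifold in $\pi_nMO\la k_0\ra$ has Adams filtration at least $3$. So does its image in $\pi_nMW$, which is therefore zero by Proposition~\ref{prop:browder}. The manifold bounds as a Wu-oriented manifold, and so its Kervaire invariant vanishes.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:surgery}]
We may assume that $\varepsilon<1/2$. For (1), suppose that $N$ exists, and glue it to the Kervaire plumbing $N'$. The resulting closed manifold is $n^\varepsilon$-connected, and its middle cohomology is $H^q(N',\partial N';\F)$. Since $N'$ is $(q-1)$-connected, the canonical Wu orientation restricts on $N'$ to the one given by its framing. So the quadratic form is that of $N'$, which has Arf invariant one. This contradicts Theorem~\ref{thm:main}.

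For (2), suppose that the surgery obstruction is nonzero. After surgery, the normal map is $q$-connected and its kernel is carried by an embedded Kervaire plumbing. The complement of this plumbing is simply connected and has the homology of $M$ with a disc removed. This contradicts (1).
\end{proof}

\end{document}
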